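\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\supp}{supp}

\title{The clustered chromatic number of graphs\\ of maximum degree $\Delta$ is $(\frac14+o(1))\Delta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every graph of maximum degree $\Delta$ can be coloured with $(\frac14+o(1))\Delta$ colours so that all monochromatic components have bounded size. The constant $\frac14$ is best possible. This closes, asymptotically, a gap left in 2003 by Alon, Ding, Oporowski and Vertigan and by Haxell, Szab\'o and Tardos. More generally, the largest maximum degree that guarantees a partition into $a$ independent sets and $b$ sets with bounded components is $(1-o(1))(\sqrt{a+b}+\sqrt b)^2$ as $a+b\to\infty$. We also show that every $n$-vertex graph of average degree $d$ has an induced planar subgraph on $(4-o(1))n/d$ vertices as $d\to\infty$, which is again best possible.
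\end{abstract}

\section{Introduction}

Graphs are finite and simple. A vertex set is \emph{$C$-clustered} if every component of the subgraph it induces has at most $C$ vertices. An \emph{$(a,b;C)$-partition} of a graph is a partition of its vertices into $a$ independent sets and $b$ $C$-clustered sets, some of which may be empty. How sparse must a graph be to have such a partition with $C$ bounded?

\subsection*{Previous results}

Choi, Dross and Ochem \cite{CDO} studied the case $a=b=1$ in terms of maximum average degree, and Cranston and Yancey \cite{CY} found the sharp bounds for that case. For many colours, the bounds of Hendrey and Wood \cite{HW} were recently superseded by Grzesik, Kopfov\'a, Kucheriya, Li and Prorok \cite{GKKLP}. They showed that $\lfloor m/2\rfloor+1$ is the exact number of clustered sets needed for maximum average degree at most $m$.

The older problem for maximum degree has remained open. Let $\chi_\star(\Delta)$ be the least $b$ such that, for some $C$, every graph of maximum degree at most $\Delta$ has a $(0,b;C)$-partition. Alon, Ding, Oporowski and Vertigan \cite{ADOV} and Haxell, Szab\'o and Tardos \cite{HST} proved that, for $\Delta\ge2$,
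\[
\Big\lfloor\frac{\Delta+6}4\Big\rfloor\le\chi_\star(\Delta)\le\Big\lceil\frac{\Delta+1}3\Big\rceil .
\]
For large $\Delta$, the best upper bound was $(\frac13-\eps_0)\Delta$ for a small constant $\eps_0>0$ \cite{HST}. The asymptotic behaviour of $\chi_\star(\Delta)/\Delta$ was unknown; see \cite{Liu,Wood}.

Berke and Szab\'o \cite{BS} considered the mixed problem. Let $D(a,b)$ be the largest $\Delta$ such that, for some $C$, every graph of maximum degree at most $\Delta$ has an $(a,b;C)$-partition. They proved $D(1,1)=3$. Up to additive constants, their general bounds place $D(a,b)$ between $a+3b$ and $2a+4b$.

There was a gap even for finding one large clustered set. Edwards and Farr showed that an $n$-vertex graph of average degree $d\ge4$ has an induced planar subgraph on at least $3n/(d+1)$ vertices \cite{EF1}. They later raised the constant $3$ to about $3.25$ for large $d$ \cite{EF2}. By the planar separator theorem, these subgraphs contain clustered sets of almost the same size.

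\subsection*{New results}

Put
\[
\Lambda(a,b)=\big(\sqrt{a+b}+\sqrt b\,\big)^2 .
\]

\begin{theorem}\label{main}
For every $\eps>0$ there is $C$ such that the following holds for all integers $a,b\ge0$ with $a+b\ge C$. Every graph of maximum degree at most $(1-\eps)\Lambda(a,b)$ has an $(a,b;C)$-partition. If $a=0$, every part can also be required to induce a planar graph.

Conversely, $D(a,b)<\Lambda(a,b)$ whenever $a+b\ge1$. Hence $D(a,b)=(1-o(1))\Lambda(a,b)$ as $a+b\to\infty$.
\end{theorem}

Since $\Lambda(0,b)=4b$, we obtain the result in the title.

\begin{corollary}\label{quarter}
$\chi_\star(\Delta)=(\frac14+o(1))\Delta$. Moreover, for large $\Delta$, $(\frac14+\eps)\Delta$ colours suffice with monochromatic components that are planar and have size bounded in terms of $\eps$ alone.
\end{corollary}

\begin{corollary}\label{planar}
For every $\eps>0$ there is $C$ such that every $n$-vertex graph of average degree $d$ has a $C$-clustered set of at least $(4-\eps)n/(d+C)$ vertices that induces a planar graph.
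\end{corollary}

The constant $4$ is best possible for each of the two properties separately. Complete graphs show this for planarity, and the line graphs in Section~\ref{prelim} show it for clustering.

Liu \cite{Liu} proved that, for $t\ge3$, the number of colours needed to colour all graphs with no $K_t$-immersion with bounded monochromatic components lies between $\chi_\star(t-3)+1$ and $\max\{\chi_\star(t-2)+1,4\}$. By Corollary~\ref{quarter}, this number is $(\frac14+o(1))t$.

\subsection*{Method}

The extremal examples are line graphs. We show that an arbitrary graph is no worse than the line graph of a linear hypergraph.

Start with weight $1/\Delta$ on every vertex. We redistribute the weight at random, nearly preserving the expected weight of each vertex and hardly increasing its expected weighted degree. At the end, almost all the edges that still carry weight lie in a family of cliques, any two of which share at most one vertex (Sections~\ref{cleaning} and~\ref{structure}). In such a family a random greedy process finds clustered sets of the right density (Section~\ref{sets}). All random choices are local, so the local lemma turns these sets into a partition (Section~\ref{finish}).

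Several ingredients have known sources. The analysis of the greedy process is in the spirit of Spencer \cite{Spencer}. The dense spots come from the sparse decomposition of \cite{HKPSSS}, and the choice among scales is as in the strong regularity lemma \cite{AFKS}. Lemma~\ref{clean} combines Erd\H os's theorem on complete partite hypergraphs \cite{Erdos} with the random-order proof of the Caro--Wei bound (see \cite{AS}). The final iteration is a standard nibble; a similar passage from local random sets to colourings appears in \cite{forb}.

We use without proof Ramsey's theorem, the Mecke formula for Poisson processes \cite{LP}, McDiarmid's inequality \cite{McD}, and the symmetric local lemma \cite{AS}.

\section{The obstruction, and conventions}\label{prelim}

\begin{proof}[Proof that $D(a,b)<\Lambda(a,b)$]
Write $\Lambda=\Lambda(a,b)$. If $b=0$, then $\Lambda=a$ and we take $K_{a+1}$. For $b\ge1$ we use an unbalanced form of the construction in \cite{ADOV,HST}. Let $p=\lceil\sqrt{(a+b)\Lambda}\,\rceil$ and $q=\lceil\sqrt{b\Lambda}\,\rceil$. Then
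\[
\frac{a+b}p+\frac bq\le1\qquad\text{and}\qquad p+q-2<\Lambda .
\]
Given $C$, let $H$ be a $(p,q)$-biregular bipartite graph of girth greater than $C$, for instance a suitable finite cover of $K_{p,q}$. Suppose $H$ has $n$ edges. Its line graph has $n$ vertices and is $(p+q-2)$-regular.

An independent set of the line graph is a matching of $H$, so has at most $n/p$ elements. A $C$-clustered set is a forest of $H$, so has fewer than $n/p+n/q$ elements. Thus $a$ sets of the first kind and $b$ of the second cover fewer than $n$ vertices.
\end{proof}

A \emph{weighting} is a nonnegative function $w$. We write $w(X)=\sum_{v\in X}w_v$ and $z_+=\max\{z,0\}$.

Our random objects on a graph $G$ are generated from independent random labels on its vertices. A label may encode many independent random variables. A random set, weighting or family of cliques is \emph{$R$-local} if its value at each vertex $v$ is a function of the labels within distance $R$ of $v$. Here the value at $v$ means the membership of $v$, the weight of $v$, or the cliques containing $v$. The function may depend arbitrarily on $G$ and $v$.

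A \emph{rule of radius $R$} computes its output at $v$ from its input and from fresh labels within distance $R$ of $v$. Applied to an $R'$-local input, it gives an $(R+R')$-local output.

When a degree bound $\Delta$ is fixed, a random set is \emph{$R$-thin} if it is contained in a random set that includes the vertices independently, each with probability at most $R/\Delta$.

\section{A random greedy process}\label{greedy}

Consider a finite set of \emph{items} with a symmetric and reflexive \emph{conflict} relation. Let $N[i]$ be the set of items in conflict with $i$. Let $x$ be a weighting with $x(N[i])\le L$ for all $i$. Give each item $i$ an independent Poisson clock on the time interval $[0,1]$, with continuous rate $\lambda_i(t)\le Qx_i$. When the clock of $i$ rings, \emph{accept} $i$ if no item of $N[i]$ has been accepted before. Let $I$ be the set of accepted items.

Let $\Phi_Y(t)$ be the event that no item of $Y$ is accepted before time $t$. Thus $\Phi_{Y\cup Z}(t)=\Phi_Y(t)\cap\Phi_Z(t)$. By considering the first acceptance in $Y$, we get
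\begin{equation}\label{evolve}
\P(\Phi_Y(t))=1-\sum_{i\in Y}\int_0^t\lambda_i(s)\,\P(\Phi_{Y\cup N[i]}(s))\,ds,
\qquad
\P(i\in I)=\int_0^1\lambda_i(s)\,\P(\Phi_{N[i]}(s))\,ds .
\end{equation}
Define
\[
(Af)(i)=\sum_{j\in N[i]}x_jf(j),\qquad
\langle f,g\rangle=\sum_ix_if(i)g(i),\qquad
\Gamma(Y,Z)=2Q\,\langle\one_Y,e^{2QA}\one_Z\rangle .
\]
The operator $A$ is self-adjoint for this form, and $\Gamma$ is subadditive in each argument.

A \emph{chain} is a sequence of rings at strictly decreasing times in which consecutive rings belong to conflicting items. Let $I_R$ be the set of $i\in I$ such that no chain of $R+1$ rings starts with a ring of $i$.

\begin{lemma}\label{process}
\leavevmode
\begin{enumerate}
\item[(a)] $|\P(\Phi_Y(s)\cap\Phi_Z(t))-\P(\Phi_Y(s))\P(\Phi_Z(t))|\le\Gamma(Y,Z)$ for all $Y,Z,s,t$.
\item[(b)] If $i$ and $j$ do not conflict, then $\P(i,j\in I)\le\P(i\in I)\P(j\in I)+2Q^2x_ix_j\Gamma(N[i],N[j])$.
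\item[(c)] Whether $i\in I_R$ depends only on the clocks within distance $R$ of $i$ in the conflict graph, and $\P(i\in I\setminus I_R)\le Qx_i(QL)^R/R!$.
\end{enumerate}
\end{lemma}

\begin{proof}
To \emph{explore from $Y$}, inspect the clocks of all items of $Y$ and declare their rings reached. Whenever a ring of $i$ at time $s$ is reached, inspect the clocks of all items of $N[i]$ and declare their rings before time $s$ reached. By induction on time, the inspected clocks determine which reached rings lead to an acceptance. So they determine every $\Phi_Y(t)$.

An item $j$ is inspected only if $j\in Y$ or some chain starts in $Y$ and ends in $N[j]$. The expected number of such chains with $\ell$ rings is at most $Q^\ell(A^\ell\one_Y)(j)/\ell!$, where the factorial comes from the ordering of the times. Hence $j$ is inspected with probability at most
\[
h_Y(j):=(e^{QA}\one_Y)(j).
\]
The event that $j$ is inspected is independent of the clock of $j$, since the exploration does not use that clock before inspecting it.

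(a) Take independent copies $\omega,\omega'$ of all the clocks. Explore from $Y$ in $\omega$ and from $Z$ in $\omega'$. Let $\omega''$ agree with $\omega$ on the items inspected by the first exploration, and with $\omega'$ elsewhere. Given the outcome of the first exploration, the uninspected clocks of $\omega$ have their original joint law. So $\omega''$ has the same law as $\omega$.

The event $\Phi_Y(s)$ holds in $\omega''$ exactly when it holds in $\omega$. The event $\Phi_Z(t)$ holds in $\omega''$ exactly when it holds in $\omega'$, unless some item is inspected by both explorations and rings in $\omega$ or $\omega'$. This exception has probability at most
\[
\sum_j2Qx_jh_Y(j)h_Z(j)=\Gamma(Y,Z).
\]
As $\omega$ and $\omega'$ are independent, (a) follows.

(b) By the Mecke formula, $\P(i,j\in I)=\iint\lambda_i(s)\lambda_j(t)\pi(s,t)\,ds\,dt$. Here $\pi(s,t)$ is the probability that, when we insert a ring of $i$ at time $s$ and a ring of $j$ at time $t$, both lead to an acceptance.

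Suppose $s<t$; the other case is symmetric. The first inserted ring affects $\Phi_{N[j]}(t)$ only if the exploration from $N[j]$ inspects $i$. As $i\notin N[j]$, this has probability at most
\[
h_{N[j]}(i)=\sum_{\ell\ge1}\frac{Q^\ell}{\ell!}\langle\one_{N[i]},A^{\ell-1}\one_{N[j]}\rangle\le\Gamma(N[i],N[j]).
\]
With (a), this gives $\pi(s,t)\le\P(\Phi_{N[i]}(s))\P(\Phi_{N[j]}(t))+2\Gamma(N[i],N[j])$. Now integrate and use \eqref{evolve}.

(c) Whether a chain of $R+1$ rings starts at $i$ is determined within distance $R$. If none does, the exploration from $\{i\}$ stays within distance $R$. The expected number of such chains is at most $Qx_i(QL)^R/R!$.
\end{proof}

We apply the process twice. The first application eliminates the edges of a graph that has no small dense subgraphs.

\begin{lemma}\label{sparse}
For all $\tau,\gamma\in(0,1]$ there are $\eta>0$ and $R$ such that the following holds for every integer $\Delta\ge1/\eta$. Let $F$ be a graph of maximum degree at most $\Delta$ in which every set of at most $2\Delta$ vertices spans at most $2\eta\Delta^2$ edges. Then there is an $R$-local random weighting $w:V(F)\to[0,\tau]$ whose support is $R$-thin and independent in $F$, such that for every vertex $v$,
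\[
\Delta\E w_v=1,\qquad\text{and}\qquad
\Delta\E[w_v\,w(Y)]\le\frac{|Y|}\Delta+\gamma\quad\text{whenever } v\notin Y,\ |Y|\le2\Delta .
\]
\end{lemma}

\begin{proof}
The items are the vertices, and two items conflict if they are equal or adjacent in $F$. Put $k=2/\tau$ and give every item weight $x=k/\Delta$. Let $L=2k$, $Q=e^L$, $q_v(t)=e^{-tx|N[v]|}$ and $\lambda_v(t)=x/q_v(t)$. Implicit constants in this proof depend only on $k$.

Let $|Y|,|Z|\le2\Delta$. Splitting each of $Y,Z$ into two sets of size at most $\Delta$ gives
\[
\langle\one_Y,A\one_Z\rangle\le x^2(16\eta\Delta^2+2\Delta)\le18k^2\eta .
\]
The function $L^{-\ell}A^\ell\one_Z$ has values in $[0,1]$ and sum at most $2\Delta$. It is therefore a convex combination of indicators of sets of size at most $2\Delta$. So $\langle\one_Y,A^{\ell+1}\one_Z\rangle\le18k^2\eta L^\ell$ for all $\ell\ge0$. Since $\sum_{u\in Y}x\one_{N[u]}=A\one_Y$, it follows that
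\begin{equation}\label{avg}
\sum_{u\in Y}x\,\Gamma(N[u],N[v])=2Q\langle\one_Y,Ae^{2QA}\one_{N[v]}\rangle=O(\eta).
\end{equation}

Let $p_v(t)=\P(\Phi_{N[v]}(t))$. By \eqref{evolve}, Lemma~\ref{process}(a) and \eqref{avg} with $Y=N[v]$,
\[
p_v(t)=1-\sum_{u\in N[v]}\int_0^t\lambda_up_up_v\,ds+O(\eta).
\]
The functions $q_v$ satisfy the same equations with no error term. Hence $\rho(t)=\max_v|p_v(t)-q_v(t)|$ satisfies $\rho(t)\le2QL\int_0^t\rho+O(\eta)$. Gr\"onwall's inequality gives $\rho=O(\eta)$, so $\P(v\in I)=(1+O(\eta))x$.

Neighbours are never both accepted. So for $v\notin Y$, Lemma~\ref{process}(b) and \eqref{avg} give
\[
\sum_{u\in Y}\P(u,v\in I)\le\frac{k^2}\Delta\Big(\frac{|Y|}\Delta+O(\eta)\Big).
\]
Let $\xi\in(0,\frac12]$. For small $\eta$ and large $R$, Lemma~\ref{process}(c) gives $\P(v\in I_R)\ge(1-\xi)x$. Put
\[
w_v=\frac{\one[v\in I_R]}{\Delta\,\P(v\in I_R)}\le\frac1{(1-\xi)k}\le\tau .
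\]
Then $\Delta\E w_v=1$ and $\Delta\E[w_vw(Y)]\le(1-\xi)^{-2}(|Y|/\Delta+O(\eta))$. This is at most $|Y|/\Delta+\gamma$ if $\xi$ and $\eta$ are small. The support lies in the set of vertices whose clocks ring, so it is $R$-thin once $R\ge Qk$.
\end{proof}

The second application is a local form of the theorem that fractional matchings in hypergraphs with small codegrees can be rounded.

\begin{lemma}\label{slots}
For all $r\in\mathbb N$ and $\eps\in(0,1)$ there are $\tau>0$ and $R$ with the following property. Consider a finite set of items with a weighting $x$, and an indexed family of subsets called \emph{slots}. Suppose each item lies in at least one and at most $r$ slots, and
\[
x(Y)\le1-\eps\ \text{ for every slot }Y,\qquad x(Y\cap Z)\le\tau\ \text{ for distinct slots }Y,Z.
\]
Say that two items conflict if they share a slot. Then a rule of radius $R$ in the conflict graph selects a random set of items, with at most one in each slot, such that:
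\begin{itemize}
\item each item $i$ is selected with probability at least $(1-\eps)x_i$;
\item any two non-conflicting items $i,j$ are both selected with probability at most $2x_ix_j$.
\end{itemize}
\end{lemma}

\begin{proof}
For a slot $Y$ put $q_Y(t)=1-tx(Y)\ge\eps$. Run the process with $\lambda_i(t)=x_i/\prod_{Y\ni i}q_Y(t)$, $L=r$ and $Q=\eps^{-r}$. Implicit constants depend only on $r$ and $\eps$.

Let $M$ be the symmetric matrix indexed by slots with $M_{YZ}=x(Y\cap Z)$. Its row sums are at most $r$. For $f\ge0$ we have $Af\le\sum_Y\langle\one_Y,f\rangle\one_Y$, and so $\langle\one_Y,A^\ell\one_Z\rangle\le(M^{\ell+1})_{YZ}$.

If $Y\ne Z$, every term in the expansion of $(M^{\ell+1})_{YZ}$ has an off-diagonal factor. Choose its position, bound it by $\tau$, and sum the other factors from the two ends. This gives $(M^{\ell+1})_{YZ}\le(\ell+1)r^\ell\tau$. Hence $\Gamma(Y,Z)=O(\tau)$ for distinct slots $Y,Z$.

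Let $p_Y(t)=\P(\Phi_Y(t))$. The set $N[i]$ is the union of the slots containing $i$. Applying Lemma~\ref{process}(a) at most $r-1$ times, with the subadditivity of $\Gamma$, gives $\P(\Phi_{N[i]}(t))=\prod_{Z\ni i}p_Z(t)+O(\tau)$. As $Y\subseteq N[i]$ for $i\in Y$, equation \eqref{evolve} becomes
\[
p_Y(t)=1-\sum_{i\in Y}\int_0^t\lambda_i\prod_{Z\ni i}p_Z\,ds+O(\tau).
\]
The $q_Y$ satisfy the same equations with no error term. So $\rho(t)=\max_Y|p_Y(t)-q_Y(t)|$ satisfies $\rho(t)\le Qr\int_0^t\rho+O(\tau)$, and $\rho=O(\tau)$. Thus $\P(i\in I)=(1+O(\tau))x_i$.

If $i,j$ share no slot, then $\Gamma(N[i],N[j])=O(\tau)$, and Lemma~\ref{process}(b) gives $\P(i,j\in I)\le(1+O(\tau))x_ix_j$. Take $\tau$ small and $R$ large, and select $I_{R-1}$. The rate $\lambda_i$ depends only on the slots containing $i$, so the rule has radius $R$.
\end{proof}

\section{Cleaning a piece of bounded weight}\label{cleaning}

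Suppose a graph is given together with $T$ partitions of its vertex set. Call a vertex set $U$ \emph{clean} if every component $K$ of the subgraph induced by $U$ has these two properties:
\begin{itemize}
\item $K$ is a clique;
\item for each of the $T$ partitions, either $K$ lies in one part, or $K$ meets every part in at most one vertex.
\end{itemize}
Subsets of clean sets are clean.

The next lemma moves weight onto a clean set. Independent sets are clean, but moving the weight onto one could make individual weights large. We need them to stay small.

\begin{lemma}\label{clean}
Let $T\in\mathbb N$, $L\ge1$, $\beta\in(0,1)$ and $s=\lceil2L/\beta\rceil$. For every $\tau'>0$ there is $\tau\in(0,\tau']$ with the following property. Take a graph on a set $X$, with $T$ partitions of $X$, and a weighting $w:X\to[0,\tau]$ with $w(X)\le L$. Then there is a random weighting $w':X\to[0,\tau']$ with
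\[
(1-\beta)w_v\le\E w'_v\le w_v\qquad(v\in X),
\]
such that in every outcome:
\begin{enumerate}
\item[(a)] $\supp w'\subseteq\supp w$ and $w'(X)\le sL$;
\item[(b)] $w'(N(v))\le w(N(v))+\beta$ for every $v\in\supp w'$;
\item[(c)] $\supp w'$ is clean, or $w'(X)\le\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W=w(X)$. If $W\le\beta$, take $w'=w$. Otherwise discard the vertices of weight zero and let $\mu=w/W$. This is a probability measure with atoms at most $\tau/\beta$. Put
\[
\delta_v=\mu(N(v)),\qquad g_v=\sum_{i=1}^s(1-\delta_v)^{i-1}\ge1 .
\]
The inequality $(1-\delta)^s\le1/(1+s\delta)$ gives
\begin{equation}\label{g}
1/g_v\le\delta_v+1/s .
\end{equation}
Let $M=\lceil L/\tau'\rceil$, $\zeta=\beta/2$ and $\theta=\beta\zeta^2/(sL)$. A \emph{box} is a product $B_1\times\dots\times B_s$ of disjoint $M$-subsets of $X$ such that:
\begin{itemize}
\item between any two of the $B_i$, either all edges or no edges are present;
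\item $\delta_v$ varies by at most $1/s$ on each $B_i$;
\item each $B_i$ is clean.
\end{itemize}

\emph{Claim. If $\tau$ is small enough, every $Z\subseteq X^s$ with $\mu^s(Z)\ge\theta$ contains a box.}

Classify the tuples $(v_1,\dots,v_s)\in Z$ by which pairs of coordinates are adjacent and by the integers $\lfloor s\delta_{v_i}\rfloor$. Some class $Z'$ has measure at least $\theta'=\theta\,2^{-s^2}(s+1)^{-s}$. By Ramsey's theorem, choose $M_0$ so that every colouring of the pairs of an $M_0$-set with $2^{T+1}$ colours has a monochromatic $M$-subset.

Sample vertices $v_{i,k}$, for $i\le s$ and $k\le M_0$, independently from $\mu$. Apply Jensen's inequality once for each coordinate. It shows that, with probability at least $(\theta')^{M_0^s}$, all the tuples $(v_{1,k_1},\dots,v_{s,k_s})$ lie in $Z'$. The probability that two samples coincide is at most $(sM_0)^2\tau/\beta$. So for small $\tau$, the class $Z'$ contains a product of $s$ disjoint $M_0$-sets.

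Within each factor, colour every pair by whether it is an edge and by which of the $T$ partitions separate it. A monochromatic $M$-subset is clean. This proves the claim.

\smallskip
Let $u_B$ be the uniform probability measure on a box $B$. Choose numbers $\alpha_B\ge0$ with maximum sum, subject to
\[
\nu:=\mu^s-\sum_B\alpha_Bu_B\ge0 .
\]
By maximality, $\supp\nu$ contains no box. Hence $\nu(X^s)\le\mu^s(\supp\nu)<\theta$. Let $X_0$ be the set of vertices $v$ with $\sum_{i=1}^s\nu\{v_i=v\}>\zeta\mu_v$. Then $\mu(X_0)\le s\theta/\zeta$. We define $w'$ by one of two procedures.

\emph{With probability $\zeta$}, put $w'=w\one_{X_0}/\zeta$. Then $w'(X)\le Ls\theta/\zeta^2=\beta$, so (a)--(c) hold. Also $w'\le\tau'$ provided that $\tau\le\zeta\tau'$.

\emph{With probability $1-\zeta$}, choose a box $B$ with probability $\alpha_B$. If no box is chosen, put $w'=0$. Otherwise call an index $i$ \emph{free} if there are no edges between $B_i$ and $B_1\cup\dots\cup B_{i-1}$. Put
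\[
w'_v=\frac W{Mg_v}\quad\text{if $v\in B_i\setminus X_0$ for a free index $i$},
\]
and $w'_v=0$ otherwise. Then $w'\le L/M\le\tau'$, and (a) holds. There are no edges between sets with distinct free indices, so $\supp w'$ is clean. If $v\in B_i\cap\supp w'$, then \eqref{g} gives
\[
w'(N(v))\le w'(B_i)\le W(\delta_v+2/s)\le w(N(v))+\beta .
\]

It remains to check the expectations. If $v\in X_0$, then $\E w'_v=w_v$. For $v\notin X_0$, let $Z_i$ be the set of tuples with $v_i=v$ and $v_1,\dots,v_{i-1}\notin N(v)$. Then $u_B(Z_i)$ is $1/M$ if $v\in B_i$ and $i$ is free, and is $0$ otherwise. So
\[
\E w'_v=(1-\zeta)\frac W{g_v}\sum_{i=1}^s(\mu^s-\nu)(Z_i).
\]
Here $\sum_i\mu^s(Z_i)=\mu_vg_v$ and $0\le\sum_i\nu(Z_i)\le\zeta\mu_v$. Hence $(1-\zeta)^2w_v\le\E w'_v\le w_v$, as required.
\end{proof}

\section{Reduction to a linear system of cliques}\label{structure}

A \emph{$(T,\tau)$-system} in a graph $G$ consists of a weighting $w:V(G)\to[0,\tau]$ and a set $\cK$ of nonempty cliques of $G[\supp w]$. We require that distinct members of $\cK$ share at most one vertex, and that each vertex lies in at most $T$ members. An edge of $G$ is \emph{stray} if no member of $\cK$ contains both its ends. Let $N^*(v)$ be the set of vertices joined to $v$ by stray edges.

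\begin{proposition}\label{system}
Let $\gamma\in(0,1)$ and $J=\lceil1/\gamma\rceil$, and let $\tau:\mathbb N\to(0,1]$ be any function. There are $T_1,\dots,T_J,R,\Delta_0$ such that the following holds for every integer $\Delta\ge\Delta_0$ and every graph $G$ of maximum degree at most $\Delta$. For each $j\le J$ there is an $R$-local random $(T_j,\tau(T_j))$-system with $R$-thin support. Writing $\E_j$ for expectation over the $j$th system, every vertex $v$ satisfies
\begin{gather}
1-2\gamma\le\Delta\E_jw_v\le1,\qquad \Delta\E_j[w_v\,w(N(v))]\le1+2\gamma\qquad(j\le J),\label{moments}\\
\frac1J\sum_{j=1}^J\Delta\E_j[w_v\,w(N^*(v))]\le4\gamma .\label{stray}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Constants.} Let $\eta_1=\frac12$. Given $\eta_j$, choose $T=T_j$ with $(1-\eta_j^2)^T\le\gamma$, and put $\beta=\gamma/T$. Let $c_0=4$, and for $t=1,\dots,T$ put
\[
L_t=c_{t-1}/\beta,\qquad s_t=\lceil2L_t/\beta\rceil,\qquad c_t=c_{t-1}+s_tL_t .
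\]
Let $\tau_T=\tau(T)$. For $t=T,\dots,1$, let $\tau_{t-1}$ be given by Lemma~\ref{clean} for $T,L_t,\beta$ and $\tau'=\tau_t$. Finally, let $\eta_{j+1}$ be the minimum of $\eta_j$ and the constant $\eta$ of Lemma~\ref{sparse} for $\tau_0$ and $\gamma$. Do this for $j=1,\dots,J$, and let $\Delta_0=1/\eta_{J+1}$. None of these constants depends on $G$ or $\Delta$.

\medskip\noindent
\textbf{Dense spots.} An \emph{$\eta$-spot} is a connected subgraph of $G$ with at most $2\Delta$ vertices and minimum degree at least $\eta\Delta$. Its diameter is at most $6/\eta$, since taking every third vertex of a shortest path gives vertices with disjoint neighbourhoods.

Choose families $\mathcal D_1\subseteq\dots\subseteq\mathcal D_{J+1}$, where $\mathcal D_j$ is a maximal family of edge-disjoint $\eta_j$-spots. Let $E_j$ be the set of edges of the spots in $\mathcal D_j$. Each vertex lies in at most $1/\eta_j$ members of $\mathcal D_j$. Let $d_j(v)$ be the number of edges of $E_{j+1}\setminus E_j$ at $v$. Then
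\begin{equation}\label{scales}
\sum_{j=1}^Jd_j(v)\le\Delta .
\end{equation}

\noindent
\textbf{Construction.} Fix $j$ and its constants, and write $\E=\E_j$. Let $F=G-E_{j+1}$. By maximality, every subgraph of $F$ on at most $2\Delta$ vertices has a vertex of degree less than $\eta_{j+1}\Delta$. So every set of at most $2\Delta$ vertices spans at most $2\eta_{j+1}\Delta^2$ edges of $F$. Let $w^0\le\tau_0$ be the random weighting given by Lemma~\ref{sparse} for $F$.

Independently of $w^0$, generate $T$ independent partitions $\mathcal P_1,\dots,\mathcal P_T$ of $V(G)$. In each, every vertex independently chooses a uniformly random member of $\mathcal D_j$ containing it, and the vertices that choose the same spot form a part. A vertex in no spot forms a part by itself. Every part has at most $2\Delta$ vertices. The ends of an edge of $E_j$ are separated by all $T$ partitions with probability at most $(1-\eta_j^2)^T\le\gamma$.

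For $t=1,\dots,T$, obtain $w^t\le\tau_t$ from $w^{t-1}$ by treating the parts $X\in\mathcal P_t$ independently:
\begin{itemize}
\item if $w^{t-1}(X)>L_t$, put $w^t=0$ on $X$;
\item otherwise apply Lemma~\ref{clean} to $G[X]$, with the restrictions to $X$ of $w^{t-1}$ and of all $T$ partitions.
\end{itemize}
Let $w=w^T$ and $U=\supp w$. Let $\cK$ be the set of components of the graphs $G[X\cap U]$, where $X$ ranges over the parts of $\mathcal P_1,\dots,\mathcal P_T$ for which $X\cap U$ is clean.

Each vertex lies in at most $T$ members of $\cK$. Suppose that $K,K'\in\cK$ arise from parts $X,X'$ and share two vertices. Then $K$ meets $X'$ twice, so $K\subseteq X'$ by cleanness. Thus $K$ is a clique of $G[X'\cap U]$ that meets the component $K'$, and $K\subseteq K'$. By symmetry $K=K'$. So $(w,\cK)$ is a $(T,\tau(T))$-system.

Each non-singleton part lies in a spot of diameter at most $6/\eta_j$. The randomness used on the part can be stored at a fixed vertex of that spot. So each step is a rule of bounded radius, and the system is $R$-local for a constant $R$. Since $U\subseteq\supp w^0$, we may also take $U$ to be $R$-thin.

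\medskip\noindent
\textbf{Proof of \eqref{moments}.} Condition on the partitions. Fix $v$, and let $X_t$ be the part of $\mathcal P_t$ containing $v$. Let $\mathcal F_t$ denote the history up to and including $w^t$. Given $\mathcal F_{t-1}$, distinct parts of $\mathcal P_t$ are treated independently, and no expected weight increases. Hence $\Delta\E w^t_v\le1$, and
\begin{equation}\label{indep}
\E[w^t_vw^t_u\mid\mathcal F_{t-1}]\le w^{t-1}_vw^{t-1}_u\qquad(u\notin X_t).
\end{equation}
Combining \eqref{indep} with Lemma~\ref{clean}(b) gives
\[
\E[w^t_v\,w^t(N(v))\mid\mathcal F_{t-1}]\le w^{t-1}_v\big(w^{t-1}(N(v))+\beta\big).
\]
Therefore $\Delta\E[w_vw(N(v))]\le1+\gamma+T\beta=1+2\gamma$.

Let $Y$ be any set of at most $2\Delta$ vertices. By Lemma~\ref{sparse} and $w^0_v\le1$, we have $\Delta\E[w^0_vw^0(Y)]\le3+\gamma\le c_0$. Using \eqref{indep} and $w^t(X_t)\le s_tL_t$, induction gives $\Delta\E[w^t_vw^t(Y)]\le c_t$ for all $t$. Apply this at time $t-1$ with $Y=X_t$. By Markov's inequality,
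\[
\Delta\E\big[w^{t-1}_v\,\one[w^{t-1}(X_t)>L_t]\big]\le c_{t-1}/L_t=\beta .
\]
Lemma~\ref{clean} loses at most a further $\beta$. So $\Delta\E w^t_v\ge\Delta\E w^{t-1}_v-2\beta$, and $\Delta\E w_v\ge1-2\gamma$.

\medskip\noindent
\textbf{Proof of \eqref{stray}.} Keep the conditioning. For $1\le t\le T$, let $Y_t$ be the set of neighbours $u$ of $v$ for which $t$ is the last index with $u\in X_t$. Let $A_t$ be the event that $w^t(X_t)\le\beta$.

If $A_t$ fails, then $X_t\cap U$ is clean by Lemma~\ref{clean}(c), so it spans no stray edge. Applying \eqref{indep} at the steps after $t$ gives
\[
\Delta\E[w_v\,w(N^*(v)\cap Y_t)]\le\Delta\E[\one_{A_t}w_v\,w(Y_t)]\le\Delta\E[\one_{A_t}w^t_v\,w^t(Y_t)]\le\beta .
\]
So $Y_1,\dots,Y_T$ together contribute at most $\gamma$ to $\Delta\E[w_vw(N^*(v))]$.

Neighbours of $v$ in $F$ contribute nothing, because $U$ is independent in $F$. Let $Y_0$ be the set of the remaining neighbours of $v$. They lie in no $X_t$, so \eqref{indep} and Lemma~\ref{sparse} give
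\[
\Delta\E[w_v\,w(Y_0)]\le\Delta\E[w^0_v\,w^0(Y_0)]\le|Y_0|/\Delta+\gamma .
\]
Now average over the partitions. Every edge from $v$ to $Y_0$ belongs to $E_{j+1}$, so $\E|Y_0|\le d_j(v)+\gamma\Delta$. Altogether,
\[
\Delta\E_j[w_v\,w(N^*(v))]\le d_j(v)/\Delta+3\gamma .
\]
Averaging over $j$ and using \eqref{scales} proves \eqref{stray}.
\end{proof}

\section{Random clustered sets}\label{sets}

Fix $\eps\in(0,\frac1{50})$. Given a system $(w,\cK)$ and a vertex $v$, list the numbers $w(K)$ for $v\in K\in\cK$. Let $\sigma_v$ be $\eps$ plus the largest entry, and let $\sigma'_v$ be $\eps$ plus the sum of the other entries. If the list is empty, both equal $\eps$. For an integer $m\ge1$ put
\[
y_m(v)=\min\Big\{\frac m{\sigma_v},\ \frac1{\sigma_v}+\frac1{\sigma'_v}\Big\}\le\frac2\eps .
\]

\begin{lemma}\label{realise}
For all $T,m\in\mathbb N$ there are $\tau>0$, $R$ and $C$ such that, given any $(T,\tau)$-system in a graph $G$, a rule of radius $R$ produces a random $C$-clustered set $S$ with
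\[
\P(v\in S)\ge(1-4\eps)\,w_v\,y_m(v)-8\eps^{-2}\,w_v\,w(N^*(v))\qquad(v\in V(G)).
\]
If $m=1$, then $S$ is independent. If $m=4$, then $G[S]$ is planar.
\end{lemma}

The idea is to allow each clique one \emph{owner} and $m-1$ \emph{guests}. A vertex may be a guest in at most one clique, and must own all its other cliques. The selected vertices then form a tree-like structure, which is cheap to cut into bounded pieces.

\begin{proof}
Write $y_v=y_m(v)$. We first show that
\begin{equation}\label{budget}
\sum_{K\ni v}\Big(y_v-\frac1{w(K)}\Big)_+\le y_v .
\end{equation}
After division by $y_v$, the left side is nondecreasing in $y_v$. So it suffices to prove the inequality with $y=1/\sigma_v+1/\sigma'_v$ in place of $y_v$. The heaviest clique contributes at most $1/\sigma'_v$. Any other clique has weight $c\le\min\{\sigma_v,\sigma'_v\}$. Expanding $c^{-1}(1-c/\sigma_v)(1-c/\sigma'_v)\ge0$ gives $y-1/c\le c/(\sigma_v\sigma'_v)$. So the other cliques contribute at most $1/\sigma_v$ in total, which proves \eqref{budget}.

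\medskip\noindent
\textbf{Selection.} Create a slot for each vertex, and slots $(K,0),\dots,(K,m-1)$ for each $K\in\cK$. The slot $(K,0)$ is for the owner of $K$. Each vertex $v$ has the following items, of total weight $(1-\eps)w_vy_v$. All of them lie in the slot of $v$.
\begin{itemize}
\item For each $K\ni v$ and $1\le i\le m-1$, there is an item of weight
\[
\frac{(1-\eps)w_v}{m-1}\Big(y_v-\frac1{w(K)}\Big)_+ .
\]
It lies in $(K,i)$, and in $(K',0)$ for every other $K'\ni v$.
\item One more item carries the remaining weight, which is nonnegative by \eqref{budget}. It lies in $(K,0)$ for every $K\ni v$.
\end{itemize}

For $v\in K$ we have $y_v\le m/w(K)$. It follows that the items of $v$ put weight at most $(1-\eps)w_v/w(K)$ in each of $(K,0),\dots,(K,m-1)$. So these slots have weight at most $1-\eps$. A vertex slot has weight at most $2\tau/\eps$. Each item lies in at most $T+1$ slots.

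Distinct slots of one clique are disjoint, and distinct cliques share at most one vertex. So the items common to two distinct slots belong to a single vertex, and have weight at most $2\tau/\eps$.

For small $\tau$ we can therefore apply Lemma~\ref{slots}. Call a vertex \emph{selected} if one of its items is selected. At most one of its items can be, so $v$ is selected with probability at least $(1-\eps)^2w_vy_v$. If $uv$ is stray, no item of $u$ shares a slot with an item of $v$. So $u$ and $v$ are both selected with probability at most $2(2/\eps)^2w_uw_v$.

Let $S'$ be the set of selected vertices $v$ such that no vertex of $N^*(v)$ is selected. Then
\begin{equation}\label{Sprime}
\P(v\in S')\ge(1-\eps)^2w_vy_v-8\eps^{-2}w_v\,w(N^*(v)).
\end{equation}
Every edge of $G[S']$ lies in a member of $\cK$, and $|K\cap S'|\le m$ for each $K\in\cK$. In particular, $S'$ is independent when $m=1$.

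\medskip\noindent
\textbf{Cutting.} Orient the incidence graph between $S'$ and $\cK$ as follows. For $v\in K\cap S'$, use the arc $K\to v$ if the selected item of $v$ lies in $(K,0)$, and the arc $v\to K$ otherwise. Every node has outdegree at most one and degree at most $\max\{T,m\}$. So each component has at most one cycle, and has a node that can be reached by a directed path from each of its nodes.

Choose $h$ with $(1-\eps)^h\le\eps$. Mark each vertex independently with probability $\eps$. Delete $v\in S'$ if it is marked. Also delete it if the directed walk from $v$ visits at least $h$ further distinct vertices of $S'$, and the first $h$ of them are unmarked. Make all deletions simultaneously, and let $S$ be the set that remains.

Given the selected items, each vertex is deleted with probability at most $2\eps$. With \eqref{Sprime}, this gives the stated bound on $\P(v\in S)$. Conflicting items belong to equal or adjacent vertices, so the whole rule has bounded radius in $G$.

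The oriented incidence graph on $S\cup\cK$ has no directed path through $h+1$ vertices of $S$. Indeed, all of them would be unmarked, so the first would have been deleted. Its components therefore have radius at most $2h$, and so have bounded size. Each component of $G[S]$ lies in one of them, so $S$ is $C$-clustered for a constant $C$.

Finally, let $m=4$. Each component of the incidence graph has at most one cycle. So each component of $G[S]$ can be built as follows. Start with a single vertex, or with a cycle that has cliques of order at most $4$ glued along distinct edges. Then repeatedly attach a clique of order at most $4$ at a single vertex. Such a graph is planar.
\end{proof}

\begin{proposition}\label{fractional}
There are $J,R,C,\Delta_0$, depending only on $\eps$, such that the following holds. Let $a,b\ge0$ be integers, not both zero. Let $G$ have maximum degree at most $\Delta$, where $\Delta\ge\Delta_0$ is an integer. Then there are $R$-local, $R$-thin random sets $I_j$ and $S_j$, for $j\le J$, such that
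\[
\frac1J\sum_{j=1}^J\big(a\,\P(v\in I_j)+b\,\P(v\in S_j)\big)\ge(1-41\eps)\frac{\Lambda(a,b)}\Delta\qquad(v\in V(G)).
\]
Each $I_j$ is an independent set and each $S_j$ is $C$-clustered. If $a=0$, each $G[S_j]$ is planar.
\end{proposition}

\begin{proof}
Choose $\tau(T)\le\eps/T$ small enough for Lemma~\ref{realise} with each of $m=1$, $m=4$ and $m=\lceil1/\eps\rceil$. Apply Proposition~\ref{system} with this function and $\gamma=\eps^3$.

Now put $m=4$ if $a=0$, and $m=\lceil1/\eps\rceil$ otherwise. Apply Lemma~\ref{realise} to the $j$th system, with parameter $1$ to obtain $I_j$ and with parameter $m$ to obtain $S_j$. These sets are local. Items of weight zero are never selected, so both sets lie in $\supp w$ and are thin.

Write $\Lambda=\Lambda(a,b)$ and $z_v=\sigma_v+\sigma'_v$. We claim that
\begin{equation}\label{CS}
a\,y_1(v)+b\,y_m(v)\ge(1-\eps)\Lambda/z_v .
\end{equation}
If $a=0$, this follows from $y_4(v)\ge4/z_v$. Otherwise put $\sigma''=\max\{\sigma'_v,\sigma_v/(m-1)\}$. Then $y_m(v)=1/\sigma_v+1/\sigma''$ and $\sigma_v+\sigma''\le\frac m{m-1}z_v$. By the Cauchy--Schwarz inequality,
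\[
a\,y_1(v)+b\,y_m(v)=\frac{a+b}{\sigma_v}+\frac b{\sigma''}\ge\frac\Lambda{\sigma_v+\sigma''}\ge\Big(1-\frac1m\Big)\frac\Lambda{z_v}.
\]
This proves \eqref{CS}.

The members of $\cK$ containing $v$ are disjoint apart from $v$. So
\[
z_v\le w(N(v))+T_jw_v+2\eps\le w(N(v))+3\eps .
\]
Using $1/z\ge2-z$ and \eqref{moments}, we get
\[
\Delta\E_j[w_v/z_v]\ge2(1-2\gamma)-(1+2\gamma)-3\eps\ge1-4\eps .
\]
Combine this with Lemma~\ref{realise}, \eqref{CS} and \eqref{stray}. The average in the statement, multiplied by $\Delta$, is at least
\[
(1-4\eps)^2(1-\eps)\Lambda-8\eps^{-2}\cdot4\eps^3(a+b)\ge(1-41\eps)\Lambda ,
\]
because $a+b\le\Lambda$.
\end{proof}

\section{From random sets to partitions}\label{finish}

\begin{proof}[Proof of Theorem~\ref{main}]
The converse was proved in Section~\ref{prelim}. For the first assertion, it is enough to take $\eps\in(0,\frac14)$ and a graph of maximum degree $\Delta\le(1-3\eps)\Lambda$, where $\Lambda=\Lambda(a,b)$. Take $J,R,C,\Delta_0$ from Proposition~\ref{fractional}, applied with $\eps/41$. Call a set \emph{good} if it is $C$-clustered and, in the case $a=0$, also induces a planar graph.

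\medskip
\emph{Claim. There is an integer $\Delta_1=\Delta_1(\eps)$ such that the following holds for all integers $d\ge\Delta_1$. From any graph of maximum degree at most $d$, one can remove at most $\eps ad/\Lambda$ independent sets and at most $\eps bd/\Lambda$ good sets so that the remaining graph has maximum degree at most $(1-\eps+2\eps^2)d$.}

\medskip
Apply Proposition~\ref{fractional} with degree bound $d$. For each $j\le J$, take $\lfloor\eps ad/(J\Lambda)\rfloor$ copies of $I_j$ and $\lfloor\eps bd/(J\Lambda)\rfloor$ copies of $S_j$, all generated from independent labels. Call these sets $Z_1,\dots,Z_n$, and note that $n\le d$. By thinness, each contains a given vertex with probability at most $R/d$. So every vertex $u$ satisfies
\[
\sum_{i=1}^n\P(u\in Z_i)\ge\eps(1-\eps)-2JR/d .
\]

Fix a vertex $v$. Let $Z'_i=Z_i\cap N(v)$ if this set has at most $d^{1/4}$ elements, and let $Z'_i=\emptyset$ otherwise. Put $k=\lceil d^{1/4}\rceil$. By thinness, the second case has probability at most $R^k/k!$, which is at most $d^{-2}$ for large $d$.

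Let $f_v=|N(v)\setminus\bigcup_iZ'_i|$. This is at least the number of neighbours of $v$ outside $\bigcup_iZ_i$. The random sets $Z'_i$ are mutually independent, so for large $d$,
\[
\E f_v\le d\exp\Big(-\eps(1-\eps)+\frac{2JR+1}d\Big)\le\Big(1-\eps+\frac32\eps^2\Big)d .
\]
Changing one $Z'_i$ changes $f_v$ by at most $d^{1/4}$. McDiarmid's inequality gives
\[
\P\big(f_v>(1-\eps+2\eps^2)d\big)\le\exp\Big(-\frac{2(\eps^2d/2)^2}{d\cdot d^{1/2}}\Big)=\exp\big(-\eps^4\sqrt d/2\big).
\]

This bad event depends only on labels within distance $R+1$ of $v$. So it is mutually independent of all but at most $d^{2R+3}$ of the other bad events. For large $d$ we have $e(d^{2R+3}+1)\exp(-\eps^4\sqrt d/2)\le1$. By the local lemma, some outcome avoids all the bad events. Removing the sets $Z_i$ in that outcome proves the claim.

\medskip
Let $d_0=\Delta$ and $d_{i+1}=\lfloor(1-\eps+2\eps^2)d_i\rfloor$. Apply the claim with $d=d_0,d_1,\dots$ for as long as $d_i\ge\Delta_1$. We have
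\[
\sum_i\frac{\eps d_i}\Lambda\le\frac\Delta{(1-2\eps)\Lambda}\le\frac{1-3\eps}{1-2\eps}\le1-\eps .
\]
So we use at most $(1-\eps)a$ independent sets and at most $(1-\eps)b$ good sets. Both properties pass to subsets, so the sets can be made disjoint.

The remaining graph has maximum degree less than $\Delta_1$, and so can be partitioned into $\Delta_1$ independent sets. At least $\eps(a+b)$ parts are still unused, and an independent set can serve as a part of either kind. Hence the partition can be completed whenever $a+b\ge\Delta_1/\eps$. Finally, increase $C$ so that $C\ge\Delta_1/\eps$.
\end{proof}

Corollary~\ref{quarter} is the case $a=0$ of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{planar}]
We may assume $\eps<1$. Apply Theorem~\ref{main} with $a=0$ and with $\eps/4$, and take a largest part. This gives constants $C,K\ge1$ such that every $n$-vertex graph of maximum degree $\Delta$ has a $C$-clustered set of size at least $(4-\eps)n/(\Delta+K)$ that induces a planar graph.

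We show by induction on $n$ that every graph with $n$ vertices and $e$ edges has such a set of size at least
\[
(4-\eps)\frac{n^2}{2e+2Kn}=(4-\eps)\frac n{d+2K},\qquad\text{where } d=\frac{2e}n .
\]
If $\Delta\le d+K$, the bound above suffices. Otherwise delete a vertex of degree $\Delta$. The quantity $2e+2Kn=n(d+2K)$ falls by $2\Delta+2K>2(d+2K)$, so it is multiplied by less than $1-2/n$. The quantity $n^2$ is multiplied by more than $1-2/n$. So the ratio increases, and induction applies.
\end{proof}

\subsection*{What remains open}

The constant $C$ given by the proof is very large, and we do not determine $D(a,b)$ exactly. For $b\ge1$, the construction in Section~\ref{prelim} gives
\[
D(a,b)\le\min\Big\{p+q-3:\ p,q\in\mathbb N,\ \frac{a+b}p+\frac bq\le1\Big\}.
\]
Equality holds for $(a,b)=(0,1)$ trivially, for $(1,1)$ by \cite{BS}, and for $(0,2)$ by \cite{HST}. We do not know whether it always holds. Our argument also does not cover list colouring.

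\end{document}
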